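# Lyapunov potentials, cone models and differential equations with a prescribed attractor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a linear image of the global attractor of the two-dimensional Navier–Stokes equations is exactly the global attractor of an ordinary differential equation with unique solutions and the same dynamics. The vector field is continuous, and smooth off the attractor. The result holds for a class of dissipative equations, for which it answers a question of Pinto de Moura, Robinson and Sánchez-Gabites. The proof replaces the dynamics outside the attractor by a cone, and then smooths a catenary Lyapunov function while controlling the velocities.

## 1. Introduction

A viscous fluid has infinitely many degrees of freedom. In the plane, however, the motions that survive in the long run fill a compact set of finite dimension, the global attractor $A$. One expects that finitely many ordinary differential equations could then replace the original equation $\dot u=\mathcal G(u)$. Following [EFNT], the authors of [PRS] asked for a linear map $L$ into $\mathbb R^n$ and an equation $\dot x=\mathcal F(x)$ with unique solutions such that:

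1. $L$ is injective on $A$,
2. $\mathcal F(Lu)=L\mathcal G(u)$ for all $u\in A$,
3. $LA$ is the global attractor of $\mathcal F$.

In Theorem 5.1 we construct such an equation for semiflows that contract modulo finitely many modes, under a Hölder condition on $A$. In Corollary 5.2 we check the hypotheses for the Navier–Stokes equations in two dimensions, with periodic or no-slip boundary conditions and any force in $L^2$.

An example shows that (3) is a real constraint. Take the cone over a Cantor set, with points running from the vertex to the tips. This space is contractible and one-dimensional. If it were the global attractor of a flow in $\mathbb R^n$, the set of tips would also be an attractor. But an attractor of a flow on a manifold has finitely many components. So the proof must use the dynamics around $A$, and not only the dynamics on $A$.

The problem is solved when there is an inertial manifold. The classical construction of one needs a spectral gap that the planar Navier–Stokes equations lack, see [Z]. The equation built in [EFNT] has the right attractor, but it is discontinuous and its solutions are not unique. In [PRS] one finds (1), (2) and uniqueness, assuming that $A-A$ has finite Assouad dimension and that $\mathcal G$ is Lipschitz on $A$. The attractor there is only close to $LA$, and (3) is left open. Approximate attractors are also obtained for discrete time in [R, RS]. See [SG] for related questions.

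Our construction resembles the treatment of isolated sets in [Ar]. There the trajectories outside an isolating neighborhood are discarded and continued abstractly. An attractor, once collapsed to a point, becomes the vertex of a cone with a linear flow. This gives a *catenary* Lyapunov function, which for an attractor means $\dot\ell=-\ell$. We perform a similar surgery without collapsing $A$, in such a way that the resulting space is Euclidean. The catenary function is then the object that we smooth.

The paper is organized as follows. In Section 2 we construct Lyapunov functions whose Hessians have a bounded number of bad directions. They give invariant neighborhoods of $A$ that are homotopically of bounded dimension (Theorem 2.5). In Section 3 these neighborhoods are assembled into a cone model in $\mathbb R^N$ (Theorem 3.3). This is only a topological flow. Its orbits need not be differentiable, and it has no relation with $L$. In Section 4, the central one, we turn any cone model into a vector field with prescribed values on the attractor (Theorem 4.1). Section 5 contains the applications.

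## 2. Lyapunov potentials

### 2.1. Squeezing semiflows

Let $C$ be a non-empty compact convex subset of a real Hilbert space $H$, and let $S$ be a continuous semiflow on $C$. Its global attractor is $A=\bigcap_{t\ge0}S(t)C$.

**Definition 2.1.** We say that $S$ is *squeezing* if there are $\gamma,\Lambda>0$ and an orthogonal projection $P$ of finite rank with the following property. For the difference $v$ of any two orbits, $|v|^2$ is locally absolutely continuous and
$$\tfrac{d}{dt}|v|^2\le-2\gamma|v|^2+2\Lambda|Pv|^2 .$$

In Sections 2 and 3 we assume that $S$ is squeezing, that each $S(t)$ is injective on $A$, and that $L\colon H\to\mathbb R^k$ is a bounded linear map injective on $A$. Rescaling time and increasing $\Lambda$, we take $\gamma=2\le\Lambda$. Note that $S(t)$ is $e^{\Lambda t}$-Lipschitz. Let $\Pi\colon H\to C$ be the nearest point projection, which is 1-Lipschitz.

### 2.2. Particles

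A *particle* is a pair $\xi=(y,r)\in C\times(0,\infty)$. It moves by $T_t\xi=(S(t)y,e^{-t}r)$, and its potential at $u\in H$ is
$$\kappa(u;\xi)=\big(1+|u-y|^2/r^2\big)^{-D}.$$
The integer $D$ is chosen below. The next lemma is the $p$-convexity of Riesz kernels, see [HL].

**Lemma 2.2.** *The Hessian of $\kappa(\cdot;\xi)$ has negative trace on every subspace of dimension $p=2D+2$.*

*Proof.* Let $\sigma=1+|u-y|^2/r^2$, and let $v'$ be the projection of $u-y$ on the subspace. The trace is $2D\sigma^{-D-1}r^{-2}\big(-p+2(D+1)|v'|^2/(r^2\sigma)\big)$, and $|v'|^2<r^2\sigma$. ∎

Particles will branch, imitating the repeated coverings used for exponential attractors [EFNT]. Put $\epsilon^2=1-1/\Lambda$. Choose $\theta>0$ and $q>1$ such that $c=\epsilon^2+2\theta^2$ satisfies $q^2c<1$. Let $Z$ be a finite $\theta$-dense subset of the unit ball of $PH$. Fix $D\ge2$ with
$$2\Lambda D|Z|(q^2c)^D\le\theta(q-1),$$
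and put $m=2D-1$. For $j\ge1$ and $z\in Z$ define
$$\xi_{j,z}=\big(\Pi(y+q^jrz),\,\theta q^jr\big),\qquad a_j=2\Lambda D\,q^{-2D(j-1)}(c/\theta^2)^D .$$
For a function $g\ge0$ of the particle, put $Bg(\xi)=\sum_{j,z}a_j\,g(\xi_{j,z})$. Summing geometric series gives
$$b:=B1<\infty,\qquad B(r^m)\le r^m,\qquad B(r^{-n})\le b\,\theta^{-n}r^{-n}\quad(n\ge 0).\tag{2.1}$$

**Lemma 2.3.** *If $u(t)$ is an orbit and $\xi(t)=T_t\xi$, then $\frac d{dt}\kappa(u(t);\xi(t))\ge-\big(B\kappa(u(t);\cdot)\big)(\xi(t))$ almost everywhere.*

*Proof.* Let $v=u-y$ and $h=|v|^2/r^2$. Then $\dot h\le2(\Lambda|Pv|^2-|v|^2)/r^2$ and $\dot\kappa=-D\kappa\dot h/(1+h)$. If $\Lambda|Pv|^2\le|v|^2$, then $\dot\kappa\ge0$.

Otherwise $|v-Pv|\le\epsilon|v|$, and $\dot\kappa\ge-2\Lambda D\kappa$. Take $j\ge1$ with $q^{2(j-1)}\le1+h<q^{2j}$, and $z\in Z$ with $|Pv-q^jrz|\le\theta q^jr$. Then $|u-\Pi(y+q^jrz)|^2\le(\epsilon^2+\theta^2)(q^jr)^2$, so $\kappa(u;\xi_{j,z})\ge(\theta^2/c)^D$. Hence $a_j\kappa(u;\xi_{j,z})\ge2\Lambda Dq^{-2D(j-1)}\ge2\Lambda D\kappa$. ∎

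### 2.3. The potential of a cloud

Let $\mu_0$ be a positive multiple of a Dirac mass at a particle of radius 1. Define finite measures $\mu_t$ by the iteration series of
$$\mu_t=T_{t-s}\mu_s+\int_s^tT_{t-\sigma}B^*\mu_\sigma\,d\sigma\tag{2.2}$$
with $s=0$. Then (2.2) holds for all $s\le t$. By (2.1), the moments $\int r^{-n}d\mu_t$ are locally bounded in $t$, and
$$\int r^m\,d\mu_t\le|\mu_0|e^{(1-m)t}\le|\mu_0|e^{-2t}.\tag{2.3}$$
Put $\Phi_t(u)=\int\kappa(u;\xi)\,d\mu_t(\xi)$. This is a positive smooth function on $H$. Each of its derivatives is bounded, locally uniformly in $t$.

**Proposition 2.4.**

1. *$\Phi_{t+\tau}(S(\tau)u)\ge\Phi_t(u)$ for $u\in C$ and $t,\tau\ge0$.*
2. *For each $\delta>0$ we have $\Phi_t(u)=O(e^{-t})$, uniformly on $\{u\in H:\operatorname{dist}(u,A)\ge3\delta\}$.*

*Proof.* Let $u(\cdot)$ be an orbit starting at time $s$, and put $g_\rho=B\kappa(u(\rho);\cdot)$. By Lemma 2.3,
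$$\kappa(u(t);T_{t-\sigma}\xi)\ge\kappa(u(\sigma);\xi)-\int_\sigma^tg_\rho(T_{\rho-\sigma}\xi)\,d\rho .$$
Insert this in (2.2), and collect the negative terms by Fubini's theorem and (2.2). We get
$$\Phi_t(u(t))\ge\Phi_s(u(s))+\int_s^t\!\!\int g_\sigma\,d\mu_\sigma\,d\sigma-\int_s^t\!\!\int g_\rho\,d\mu_\rho\,d\rho=\Phi_s(u(s)).$$

For (2), define $\lambda$ by $\lambda m=2^mb+1$, and put
$$l(y)=\sup_{t\ge0}e^{\lambda t}\big(\operatorname{dist}(S(t)y,A)-\delta\big)_+ .$$
Only a bounded interval of times matters, so $l$ is Lipschitz. Also $l(S(t)y)\le e^{-\lambda t}l(y)$. The center of $\xi_{j,z}$ is within $q^jr$ of $y$, so $B(l^m)\le2^mb\,l^m+\mathrm{const}\cdot r^m$. By (2.2), (2.3) and Gronwall's lemma, $\int l^m\,d\mu_t=O(e^{-t})$.

Now let $\operatorname{dist}(u,A)\ge3\delta$. For every particle, either $l(y)\ge\delta$ or $|u-y|\ge\delta$. In both cases $\kappa(u;\xi)\le\delta^{-m}(l(y)^m+r^m)$. Integrate against $\mu_t$. ∎

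### 2.4. Thin neighborhoods

**Theorem 2.5.** *There are an integer $d$, a positive non-increasing function $\varepsilon(t)\to0$, and a decreasing family of compact neighborhoods $M_t$ of $A$ in $C$, $t\ge 0$, such that:*

1. *$M_0=C$, $\bigcap M_t=A$ and $S(\tau)M_t\subset M_{t+\tau}$;*
2. *for $\tau>0$, the map $S(\tau)\colon M_t\to M_{t+\tau}$ is homotopic to a map that factors through a compact polyhedron of dimension at most $d$, by a homotopy with tracks of diameter at most $\varepsilon(t)$.*

*Proof.* Let $U_t=\int_t^\infty\Phi_\sigma\,d\sigma$. On $A$ we have $\Phi_\sigma\ge\min_C\Phi_0>0$, so $U_t=\infty$ there. By Proposition 2.4, $U_t$ is finite and continuous off $A$. Being lower semicontinuous, it is a continuous map $H\to(0,\infty]$. Scale $\mu_0$ so that $U_0\ge1$ on $C$, and put
$$N_t=\{u\in C:U_t(u)\ge1\},\qquad W_t=\{u\in H:U_t(u)>1\}.$$
Then $S(\tau)N_t\subset N_{t+\tau}$, and $\sup_{N_t\cup W_t}\operatorname{dist}(\cdot,A)\to0$. Also $\Pi W_t\subset N_t$, because $\Pi$ does not increase distances to points of $C$.

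We take $M_t=N_{t/2}$. Since $S(\tau)M_t\subset N_{t/2+\tau}$, it suffices to deform the inclusion $N_{t'}\subset N_t$, for $t<t'$, as in (2).

We have $N_{t'}\subset W_t$. So for large $t''$ the smooth function $F=\int_t^{t''}\Phi_\sigma\,d\sigma$ exceeds 1 on $N_{t'}$. Choose a finite-dimensional subspace $E\supset(\ker L)^\perp$ so that the segments joining the points of $N_{t'}$ to their orthogonal projections on $E$ lie in $\{F>1\}$. The map $L$ is constant on these segments.

Let $\varphi_s$ be the gradient flow of $F$ along the fibers of $L|E$. Let $c_0>1$ be the minimum of $F$ on the projection of $N_{t'}$, and put $Y=\bigcap_{s\ge0}\varphi_s(E\cap\{F\ge c_0\})$. This set is compact and invariant.

By Lemma 2.2, in each fiber $\varphi_1$ uniformly contracts $p$-dimensional volumes along $Y$. A compact invariant set with this property has Hausdorff dimension at most $p$ [DO]. Thus the fibers of $L|Y$ have dimension at most $p$. Hurewicz's theorem on maps that lower dimension [HW] gives $\dim Y\le d:=p+k$.

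Cover $Y$ by finitely many very small open subsets of $E$, with multiplicity at most $d+1$. Let $Q$ be the nerve, $r$ a barycentric map to $Q$, and $i\colon Q\to E$ the piecewise affine map sending each vertex to a point of its set. The deformation has three steps:

- project on $E$;
- follow $\varphi_s$ until the image lies in the domain of $r$;
- move linearly to $i\circ r$.

If the cover is fine enough, then $i(Q)$ and all the tracks lie in $W_t$, and $L$ varies by at most $e^{-t}$ on each track. Since $L$ is injective on the compact set $A$,
$$\sup\{|u-u'|:u,u'\in W_t,\ |Lu-Lu'|\le e^{-t}\}\to0 .$$
Composing the deformation with $\Pi$ finishes the proof. ∎

## 3. A cone model

### 3.1. Telescopes

We write ANR for absolute neighborhood retract, and use the following criterion [BeM, Proposition 2.1]. Let $X$ be a finite-dimensional compact metric space, and $T$ a dense open subset that is an ANR. Suppose that every neighborhood $U$ of a point of $X\setminus T$ contains a neighborhood $U'$ such that all spheres in $U'\cap T$ contract in $U\cap T$. Then $X$ is an ANR and $X\setminus T$ is a Z-set. In particular, $X$ is homotopy equivalent to $T$.

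**Proposition 3.1.** *There is a contractible compact ANR $X=A\sqcup T$ of finite dimension, with a semiflow $\Theta$ equal to $S$ on $A$. The set $T$ is forward invariant and carries a non-negative function that increases at unit speed along the orbits.*

*Proof.* Put $t_0=0$, $\tau_j=\min(1,\sqrt{\varepsilon(t_j)})$ and $t_{j+1}=t_j+\tau_j$. Then $t_j\to\infty$ and $\tau_j\to0$. For each fixed $s$,
$$\sum_{t\le t_j\le t+s}\varepsilon(t_j)\to0\quad\text{as }t\to\infty.\tag{3.1}$$
Write $M^j=M_{t_j}$. Theorem 2.5 gives polyhedra $Q_j$ and maps $r_j\colon M^j\to Q_j$ and $i_j\colon Q_j\to M^{j+1}$, with $f_j=i_jr_j$ homotopic to $S(\tau_j)$.

The *telescope* of a sequence of maps $h_j\colon X_j\to X_{j+1}$ is the union of the sets $X_j\times[t_j,t_{j+1}]$, with $(x,t_{j+1})$ glued to $(h_jx,t_{j+1})$. It has a time function, and a semiflow that increases time at unit speed. Let $T$, $T'$ and $T''$ be the telescopes of $r_{j+1}i_j$, $f_j$ and $S(\tau_j)$, respectively. Let $\mathcal M=\{(u,t):u\in M_t\}$.

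The *place* of $(q,t)\in Q_j\times[t_j,t_{j+1})\subset T$ is $i_jq$. In the other three spaces the place is the first coordinate. Interpolating linearly between $i_jq$ and $f_{j+1}i_jq$ gives a continuous map $\nu\colon T\to C$, which differs from the place by $o(1)$ as $t\to\infty$.

Let $X$ be the closure of the graph of $\nu$ in $C\times(T\cup\{\infty\})$. Since $f_j(a)\to a$ for $a\in A$, we have $X=T\sqcup A$. The set $T$ is an ANR, and $\dim X\le\max(d+1,k)$.

Successive places along an orbit of $T$ satisfy $u_{j+1}=f_{j+1}(u_j)$, which is within $\varepsilon(t_{j+1})$ of $S(\tau_{j+1})u_j$. By (3.1) and the Lipschitz property of $S$, the semiflow of $T$ extends continuously by $S$ on $A$.

Call a map or homotopy *small* if it changes time and place by $o(1)$ as $t\to\infty$. We claim that there are small maps $T\to\mathcal M\to T$ whose composition is homotopic to the identity by a small homotopy. It suffices to prove this for three consecutive pairs.

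*$T$ and $T'$.* Let $t\mapsto t^+$ be piecewise affine with $t_j^+=t_{j+1}$. Use $(q,t)\mapsto(i_jq,t^+)$ and $(u,t)\mapsto(r_ju,t)$. The composition moves each point along its orbit for time $t^+-t$.

*$T'$ and $T''$.* In each cylinder, run through the target cylinder in the first half of the interval. In the second half follow the homotopy between $S(\tau_j)$ and $f_j$, in the appropriate direction. In the composition, that homotopy is followed by its reverse, and the two cancel.

*$T''$ and $\mathcal M$.* Let $\chi$ be piecewise affine with $\chi(0)=0$ and $\chi(t_{j+1})=\tau_j$. For $t\in[t_j,t_{j+1}]$ use
$$(u,t)\mapsto(S(t-t_j)u,t)\quad\text{and}\quad(u,t)\mapsto(S(\chi(t)-t+t_j)u,t).$$
The composition is $(S(\chi(t))u,t)$. It is joined to the identity by $(S(s\chi(t))u,t)$, $0\le s\le1$. This proves the claim.

Lowering $t$ deforms $\mathcal M$ into the convex set $C\times\{0\}$, so $T$ is contractible. Next fix $a\in A$ and a large $t$. A sphere of $T$ close enough to $a$ is sent to a sphere of $\mathcal M$ with times above $t$, and with places in a small ball of $C$ about $a$ contained in $M_t$. Lower it to time $t$, contract it linearly, and map the contraction back to $T$. By the claim, the original sphere contracts in $T$ near $a$. Now the criterion applies. ∎

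### 3.2. Sliding

Embed $X$ in a subspace of codimension 3 of $\mathbb R^N$, with $N\ge6$. By general position, maps of 2-complexes can be pushed off $X$. A closed ANR with locally simply connected complement, in a manifold of dimension at least 6, has a mapping cylinder neighborhood [Q, Theorem 3.1.1]. So $X$ has an open neighborhood
$$O=X\cup_\pi\big(\Sigma\times[0,\infty)\big),$$
where $\Sigma$ is a closed topological manifold and $\pi\colon\Sigma\to X$ is continuous. Let $\eta\colon O\to[0,\infty)$ be the height.

The set $O$ is contractible, and $\Sigma\simeq O\setminus X$ is simply connected. Thus $O$ is simply connected at infinity, and $O\cong\mathbb R^N$ by [St].

Extend $\Theta$ to $O$ as follows. A point slides down at unit speed until it reaches $X$, and then follows $\Theta$. The maps $\Theta_t$ are proper.

**Proposition 3.2.** *If $W\subset O$ is an open ball, then $W'=\Theta_1^{-1}(W)$ is contractible.*

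*Proof.* The orientable manifold $\mathcal W=\{(z,t)\in O\times[0,1]:\Theta_tz\in W\}$ has boundary $W\times\{0\}\sqcup W'\times\{1\}$. The homotopy $(\Theta_{st}z,(1-s)t)$ is a proper deformation retraction onto $W\times\{0\}$. So $H_c^*(\mathcal W,W\times\{0\})=0$. By Lefschetz duality $H_*(\mathcal W,W'\times\{1\})=0$. Hence $W'$ is acyclic.

The set $W'\cap\{\eta>1\}$ is homeomorphic to $W\setminus X$, which is simply connected. So it remains to move any loop of $W'$ above height 1. We may assume that the loop misses $X$, and write it as $(\sigma(\vartheta),h(\vartheta))$.

For small $\delta>0$, push the map $(\vartheta,s)\mapsto\Theta_s(\sigma(\vartheta),\delta)$, $0\le s\le1$, slightly off $X$, without changing it at $s=0$. Let $\tilde\sigma(\vartheta,s)$ be the $\Sigma$-coordinate of the result. Then $\tilde\sigma(\vartheta,0)=\sigma(\vartheta)$, and $\pi\tilde\sigma(\vartheta,s)$ is as close as we wish to $\Theta_s\pi\sigma(\vartheta)$.

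With $n=(1-h)_+$, consider the loops $(\tilde\sigma(\vartheta,sn),h+sn)$, $0\le s\le1$. Their images under $\Theta_1$ stay close to the image of the original loop, so they lie in $W'$. The last loop has height at least 1. Raise it a little. ∎

### 3.3. Complete orbits

A *cone model* is a continuous flow $\psi$ on $\mathbb R^N$, $N\ge6$, together with a proper continuous function $\ell\colon\mathbb R^N\to[0,\infty)$ such that $\ell\circ\psi_t=e^{-t}\ell$ and $\{\ell=1\}$ is a topological manifold. Its global attractor is $\{\ell=0\}$.

**Theorem 3.3.** *There is a cone model whose flow on $\{\ell=0\}$ is conjugate to $S|A$.*

*Proof.* We use inverse limits as Barge and Martin do [BaM]. Extend $\Theta$ to $S^N=O\cup\{\infty\}$ by fixing $\infty$. By Proposition 3.2, the point inverses of $\Theta_1$ are cell-like. A cell-like self-map of $S^N$, $N\ge5$, is a uniform limit of homeomorphisms [Si1]. The inverse limit of a compact metric space under such a map is homeomorphic to that space [Br].

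Hence the space of complete orbits $\omega\colon\mathbb R\to S^N$ of $\Theta$ is a sphere. Remove the constant orbit at $\infty$, and let $\psi$ be the shift flow on the remaining copy of $\mathbb R^N$.

By Proposition 3.1, a complete orbit contained in $X$ lies in $A$. These orbits form a copy of $A$, since $S(t)$ is bijective on $A$. Every other orbit has height $(t_*-t)_+$ for some $t_*$. Define
$$\ell(\omega)=\lim_{t\to-\infty}e^{t+\eta(\omega(t))}.$$
This is $e^{t_*}$ off $A$, and 0 on $A$. The limit is uniform, so $\ell$ is continuous. It is proper, it satisfies $\ell\circ\psi_t=e^{-t}\ell$, and $\{\ell=1\}\cong\Sigma$. Undoing the rescaling of time made in Section 2.1 only replaces $\ell$ by a power of it. ∎

## 4. From cone models to vector fields

The purpose of this section is to prove the following result.

**Theorem 4.1.** *Let $(\psi,\ell)$ be a cone model on $\mathbb R^N$ with attractor $A$. Let $h\colon A\to\mathbb R^k$ be continuous and injective, with $\frac d{dt}h(\psi_ta)=V(\psi_ta)$ for a continuous map $V\colon A\to\mathbb R^k$. Put $K=h(A)\times\{0\}$. Then there is a bounded continuous vector field $\mathcal F$ on $\mathbb R^k\times\mathbb R^N$, smooth off $K$, such that:*

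1. *$\mathcal F(h(a),0)=(V(a),0)$ for $a\in A$;*
2. *a solution that meets $K$ is contained in $K$;*
3. *$K$ attracts bounded sets uniformly.*

### 4.1. Two smoothing lemmas

We need the following results. The manifolds $M$ in (a), (b) and (d) have no boundary, and in (a) and (b) they have dimension at least 5.

**(a)** *Concordance implies isotopy* [KS, Essay I, Theorem 4.1]. Suppose a smooth structure on $M\times[0,1]$ agrees with a product structure near $M\times\{0\}$ and near $Y\times[0,1]$, with $Y$ closed. Then it is carried to that product structure by a homeomorphism arbitrarily close to the identity and equal to it near those two sets.

**(b)** *Product structure theorem* [KS, Essay I, Theorem 5.1 and Remark 1]. Suppose a smooth structure on $M\times\mathbb R$ is a product near $Y\times\mathbb R$, with $Y$ closed. Then it is carried to a product structure by a homeomorphism equal to the identity near $Y\times\mathbb R$, and arbitrarily close to the identity in the strong topology.

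**(c)** *Union lemma* [Si2, §6]. For a proper topological submersion onto $\mathbb R$, a product chart given near a compact part of a fiber agrees, near that part, with a product chart about the whole fiber.

**(d)** *Fragmentation* [EK, Theorem 5.1 and the proof of Corollary 1.3]. Fix a finite open cover of a compact manifold $M$. A homeomorphism close enough to the identity is a product of homeomorphisms as close to the identity as we wish, one supported in each member of the cover.

**Lemma 4.2.** *Every continuous isotopy $h_t$ of $S^N$, $N\ge6$, defined on a compact interval and starting at the identity, is a uniform limit of smooth isotopies.*

*Proof.* Let $\theta$ be a homeomorphism with compact support in an open ball $U\cong\mathbb R^N$. Pull back the smooth structure of $U\times[0,1]$ by the Alexander isotopy from the identity to $\theta$. By (a), $\theta$ is close to a diffeomorphism $\theta'$ with compact support in $U$. This argument is in [Mu].

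Put $\theta'_\lambda(z)=\lambda\theta'(z/\lambda)$. As $\lambda$ decreases from 1 to a small value, $\theta'(\theta'_\lambda)^{-1}$ is a smooth isotopy, compactly supported in $U$, from the identity to a map close to $\theta$.

Now cover $S^N$ by balls of diameter less than $\delta$, and subdivide the time interval finely. Suppose that a smooth isotopy $h'$ has been built up to time $t_j$, with $h'_{t_j}$ very close to $h_{t_j}$. Factor $h_{t_{j+1}}(h'_{t_j})^{-1}$ by (d), with all partial products within $\delta$ of the identity. Run the smooth isotopies of the factors one after another, making them stationary near their ends. The error stays below $5\delta$, and at time $t_{j+1}$ it is as small as we wish. ∎

**Lemma 4.3.** *Let $M$ be a smooth manifold of dimension at least 6, and $\varphi\colon M\to\mathbb R$ a proper topological submersion. Suppose that $\varphi$ is a smooth submersion on a neighborhood $\mathcal U$ of a closed set $Z$. Then there is a smooth submersion $\varphi'$, equal to $\varphi$ near $Z$, with $|\varphi'-\varphi|\le2$.*

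*Proof.* Let $Y\subset\mathcal U$ be closed. By (c), each level $M_c$ has a level-preserving product chart $\beta\colon M_c\times J\to\varphi^{-1}(J)$, with $J$ a short interval about $c$, that is *adapted* to $Y$. By this we mean that there is a compact smooth domain $Q\subset M_c\cap\mathcal U$ such that $\beta$ is a smooth embedding into $\mathcal U$ near $Q\times J$, and $Y\cap\varphi^{-1}(J)\subset\beta(\operatorname{int}Q\times J)$.

Divide $\mathbb R$ into intervals $I_j=[c_j,c_{j+1}]$ of length at most 1, each covered by a chart $(\beta_j,Q_j)$ adapted to $Z$. Let $Z'=\bigcup\beta_j(Q_j\times I_j)$.

Apply (b) in charts adapted to $Z'$, over short disjoint open intervals about the $c_j$. This replaces $\varphi$ by its composition with a homeomorphism that is the identity near $Z'$ and outside the corresponding slabs. The new function is a smooth submersion near every level $c_j$.

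Now $\varphi^{-1}(I_j)\setminus\beta_j(\operatorname{int}Q_j\times I_j)$ is a compact smooth cobordism with a product side boundary, and it is homeomorphic to a product. Its Whitehead torsion vanishes by [Ch]. By the $s$-cobordism theorem it carries a smooth function to $I_j$, without critical points, that agrees with $\varphi$ near its boundary. These functions, together with $\varphi$ on $Z'$, define $\varphi'$. ∎

### 4.2. Adding linear directions

Let $g\colon\mathbb R^N\to\mathbb R^k$ be a bounded continuous extension of $h+V$, and put
$$e(y)=\int_0^\infty \exp(-t)\,g(\psi_{-t}y)\,dt .$$
Then $e=h$ on $A$, and $\dot e=g-e$ along $\psi$. On $E=\mathbb R^k\times\mathbb R^N$ consider the *model flow*, in which $y$ follows $\psi$ and
$$\dot x=G(x,y):=g(y)-x .$$
The vector $w=x-e(y)$ satisfies $\dot w=-w$. The attractor is $\tilde A=\{(h(a),a):a\in A\}$, and $G=V$ there. On $E^\circ=E\setminus\tilde A$ define
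$$f=\tfrac12\log\big(\ell(y)^2+|w|^2\big).$$
This function is proper, is smooth in $x$, and decreases at unit speed along the model flow. Its levels are topological manifolds. Indeed, where $w\ne0$ they are parametrized by $y$ and $w/|w|$. Where $\ell\neq0$ they are parametrized by $w$ and the point of $\{\ell=1\}$ on the orbit of $y$.

The model flow has the right $x$-velocity, but it is not smooth in $y$. Where $G\ne0$ we can smooth it locally, using a coordinate of $x$ as a clock. For a vector $Y$ of $E$ we denote by $Y_x$ its component in $\mathbb R^k$.

**Lemma 4.4.** *Let $\mathcal K\subset E^\circ$ be a compact set on which some coordinate of $G$ has a constant non-zero sign. For every $\delta>0$ there are a smooth function $f'$ and a smooth field $Y$ near $\mathcal K$ such that $|f'-f|$, $|Y_x-G|$ and $|Yf'+1|$ are at most $\delta$ on $\mathcal K$.*

*Proof.* Say $G_1>c>0$ on $\mathcal K$. Replace $G_1=g_1(y)-x_1$ by $\max(G_1,c)$, and call the result $\tilde G$. This does not change the flow near $\mathcal K$. The pair $(x_1,y)$ evolves autonomously, with $\dot x_1\ge c$. So passing from a fixed hyperplane $x_1=\alpha$ to the hyperplane $x_1=t$ defines an isotopy $h_t$ of $\mathbb R^N$. It extends to $S^N$.

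Take smooth isotopies $h_t^n\to h_t$ by Lemma 4.2, and smooth maps $G^n\to\tilde G$. Let $Y^n$ be the smooth field with $\dot x=G^n(x,y)$ along which $y_0=(h^n_{x_1})^{-1}y$ is constant. On its orbits $\dot x=G^n(x,h^n_{x_1}y_0)$.

The limit equation $\dot x=\tilde G(x,h_{x_1}y_0)$ has unique solutions. Its first component is a scalar autonomous equation with positive right-hand side, and the others are linear. Hence, for some $\tau>0$, the flows $\Psi^n_t$ of $Y^n$ converge to the model flow, uniformly near $\mathcal K$ and for $0\le t\le\tau$.

Let $f^\sharp$ be a close smooth approximation of $f$, and put
$$f'=\frac\tau2+\frac1\tau\int_0^\tau f^\sharp\circ\Psi_t^n\,dt .$$
Then $Y^nf'=(f^\sharp\circ\Psi^n_\tau-f^\sharp)/\tau$. For large $n$ the three estimates hold with $Y=Y^n$. ∎

### 4.3. Lenses

The local functions of Lemma 4.4 are close to each other only in the $C^0$ sense, so a partition of unity cannot join them. We will switch between them across thin walls transverse to $G$, and add a steep descent on each wall. Define
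$$\omega(s)=\sup\{|G(x,y)-G(x,y')|:\ f(x,y)\le s+2,\ f(x,y')\le s+2\}.$$
Since $h$ is injective, $\omega(s)\to0$ as $s\to-\infty$. Fix a continuous function $\varepsilon>\sqrt k\,\omega$ with $\varepsilon(s)\to0$ as $s\to-\infty$, and put
$$Z=\{z\in E^\circ: f(z)\le0,\ |G(z)|\ge\varepsilon(f(z))\}.$$

**Proposition 4.5.** *There are a constant $C_*$ and a topological submersion $\varphi\colon E^\circ\to\mathbb R$, with $|\varphi-f|\le1$, that is a smooth submersion near $Z$. At each point of $Z$ there is a vector $Y$ with*
$$-C_*<d\varphi(Y)<0,\qquad|Y_x-G|<\varepsilon(f).$$

*Proof.* We treat the level as an independent variable $s$. Let
$$\Omega=\{(x,y,s):|f(x,y)-s|\le1\},$$
regarded as a space over the base of pairs $p=(x,s)$. The part of $\Omega$ over a compact set is compact. Let $\mathcal B$ be the closed set of pairs $(x,s)$ for which there is $y$ with $(x,y)\in Z$ and $(x,y,s)\in\Omega$.

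*Step 1: the lenses.* Fix $p_0=(x_0,s_0)\in\mathcal B$. By the choice of $\varepsilon$, there are an index $i$ and a sign such that $\pm G_i>0$ on the fiber of $\Omega$ over $p_0$. The same holds over nearby points. Put $t=\pm(x-x_0)_i+s-s_0$ and
$$u=t+r^2-|p-p_0|^2,\qquad v=t-r^2+|p-p_0|^2 .$$
The *lens* $\{u>0>v\}$ is a neighborhood of $p_0$ contained in the ball of radius $r$. For small $r$, the differentials $du$ and $dv$ are close to $dt$ on the closed ball of radius $2r$.

So we can cover $\mathcal B$ by lenses, indexed by $j\ge1$, whose closed balls $B_j$ of radius $2r_j$ form a locally finite family in $\{s\le2\}$. We require that Lemma 4.4 applies to the projection $\mathcal K_j\subset E^\circ$ of the part of $\Omega$ over $B_j$.

We also obtain constants $c_j\in(0,1/2]$ and $C_0$ with the following property. Call a vector $\nu$ of the base *rising* at $(x,y,s)\in\Omega$ if $\nu=\partial_s$, or if $\nu=(\xi,0)$ with $|\xi-G(x,y)|\le c_j$ for all $j$ such that $(x,s)\in B_j$. Over $B_j$, every rising vector satisfies
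$$|\nu|\le C_0,\qquad c_j\le du_j(\nu),\,dv_j(\nu)\le C_0,$$
and $\partial_su_j,\partial_sv_j\ge1/2$. The constant $C_0$ does not depend on $j$, because $G$ is bounded on $\{f\le3\}$.

*Step 2: walls and ramps.* We will choose positive numbers $a_j$, $\delta_j$ and $\eta_j\le r_j^2$, in this order. Fix a smooth function $\beta\colon\mathbb R\to[0,1]$ equal to 0 on $(-\infty,-1]$ and to 1 on $[0,\infty)$. Let $\zeta_j\colon B_j\to[0,1]$ be a smooth cutoff, supported in the interior and equal to 1 on the ball of radius $3r_j/2$. Define
$$\chi_j=\beta(u_j/\eta_j)\,\beta(-v_j/\eta_j),\qquad R_j=-a_j\zeta_j\big(\arctan(u_j/\eta_j)+\arctan(v_j/\eta_j)\big),$$
$$\sigma_j=\frac{a_j\zeta_j}{\eta_j}\Big(\frac1{1+(u_j/\eta_j)^2}+\frac1{1+(v_j/\eta_j)^2}\Big).$$
The function $\chi_j$ equals 1 on the lens and is supported in $\{\zeta_j=1\}$. The *wall* $W_j$ is the part of its support where $|u_j|\le\eta_j$ or $|v_j|\le\eta_j$. Off $W_j$, the function $\chi_j$ is locally constant with value 0 or 1. On $W_j$ we have $\sigma_j\ge a_j/(2\eta_j)$. Hence, for rising $\nu$,
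$$|d\chi_j(\nu)|\le C_1\sigma_j/a_j,\tag{4.1}$$
with $C_1$ independent of $j$, $a_j$ and $\eta_j$.

Put $R=\sum R_j$, $\sigma=\sum\sigma_j$ and $\sigma'=\sum c_j\sigma_j\le\sigma/2$. Choose the $a_j$ so small that $|R|\le1/8$, and that the terms of $dR(\nu)$ containing the $d\zeta_j$ have total size at most $1/8$. This choice does not depend on the $\eta_j$. For rising $\nu$ we get
$$-\tfrac18-C_0\sigma\le dR(\nu)\le\tfrac18-\sigma',\qquad\partial_sR\le\tfrac18-\tfrac\sigma2 .\tag{4.2}$$

*Step 3: gluing.* Choose $\delta_j\le1/8$ so small that:

- $\delta_j<\varepsilon(f)$ on $\mathcal K_j$;
- $\delta_j\le c_i$ whenever $B_i$ meets $B_j$;
- for every $i$, $\ C_1\sum_{j:\,B_j\cap B_i\ne\emptyset}\delta_j\le a_ic_i/4$.

Let $f_j$ and $Y_j$ be given by Lemma 4.4 for $\mathcal K_j$ and $\delta_j$. Put $f_0=f$, $\pi_j=\chi_j\prod_{i<j}(1-\chi_i)$ and $\pi_0=1-\sum_{j\ge1}\pi_j$. On $\Omega$ define
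$$F(x,y,s)=\sum_{j\ge0}\pi_j(x,s)f_j(x,y)+R(x,s).$$
Then $|F-f|\le1/4$. By (4.1), for rising $\nu$,
$$\Big|\sum_{j\ge0}f_j\,d\pi_j(\nu)\Big|=\Big|\sum_{j\ge1}(f_j-f)\,d\pi_j(\nu)\Big|\le\sigma'/4 .\tag{4.3}$$
Over $B_i$, the quantity $\sum_j\pi_j\,|d_xf_j(G)|$ has a bound that does not depend on the widths. Choose $\eta_i$ so small that
$$1+\sum_{j\ge 0}\pi_j\,|d_xf_j(G)|\le c_i\sigma_i/4\quad\text{over }W_i.\tag{4.4}$$

By (4.2) and (4.3),
$$1-\partial_sF\ge(1+\sigma)/4 .\tag{4.5}$$
So the equation $F(x,y,s)=s$ has a unique solution $s=\varphi(x,y)$. It is continuous, and $|\varphi-f|\le1/4$. If $(x,y)\in Z$ then $(x,\varphi)$ lies in a lens, where $\pi_0=0$. Hence $\varphi$ is smooth near $Z$.

*Step 4: descent.* Fix $(x,y)$ and $s=\varphi(x,y)$. We find a motion along which $F(\cdot,\cdot,s)$ has derivative in $[-2-(C_0+1)\sigma,\,-1/2]$. There are three cases.

- If $(x,s)$ lies on a wall, freeze $y$ and move $x$ with velocity $G(x,y)$. The bounds follow from (4.2), (4.3) and (4.4).
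- If it lies on no wall and $\pi_j=1$ for some $j\ge1$, then $F=f_j+R$ nearby. Use $Y_j$, whose $x$-velocity is rising, and (4.2).
- If it lies on no wall and $\pi_0=1$, then $F=f+R$ nearby. Use the model flow and (4.2).

In each case $\varphi$ is strictly decreasing along the orbits of a local flow. This flow is a translation, a smooth flow or the model flow, so it has local cross sections that are manifolds. Therefore $\varphi$ is a topological submersion.

Near $Z$ only the first two cases occur. There $d\varphi(Y)=dF(Y)/(1-\partial_sF)$, with $dF$ taken at fixed $s$. By (4.5) this number is negative and bounded below by a constant. The estimate for $Y_x-G$ holds by the choice of $\delta_j$. ∎

### 4.4. The vector field

*Proof of Theorem 4.1.* Apply Lemma 4.3 to the function of Proposition 4.5. We obtain a smooth submersion $\varphi'$ on $E^\circ$, equal to $\varphi$ near $Z$, with $|\varphi'-f|\le3$.

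At each point of $E^\circ$ we look for a vector $Y$ with $d\varphi'(Y)<0$. If $f\le0$ we also ask that
$$d\varphi'(Y)>-C_*,\qquad|Y_x-G|<2\varepsilon(f).\tag{4.6}$$
On $Z$ such a vector is given by Proposition 4.5. At the other points with $f\le0$ we have $|G|<\varepsilon(f)$, so any short descending vector works. The conditions are convex in $Y$ and persist at nearby points. A partition of unity gives a smooth field $Y$ on $E^\circ$ that satisfies them everywhere. By (4.6), $Y_x$ extends continuously to $\tilde A$ with value $V$.

It remains to change the vertical coordinate, preserving $x$, so that the vertical velocity tends to zero at the attractor.

First we move $\tilde A$ to $K$. Let $\nu_n\colon\mathbb R^k\to\mathbb R^N$ be bounded smooth maps converging uniformly, and very fast, to an extension of $h^{-1}$. Let $\lambda_n(x,z)$ be smooth cutoffs equal to 1 on $K$ and supported within $2^{-n}$ of $K$. Then
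$$\nu(x,z)=\nu_0(x)+\sum_n\lambda_n(x,z)\big(\nu_{n+1}(x)-\nu_n(x)\big)$$
is continuous, smooth off $K$, and $\frac12$-Lipschitz in $z$. So $(x,z)\mapsto(x,z+\nu(x,z))$ is a homeomorphism of $E$ that takes $K$ to $\tilde A$ and is a diffeomorphism off $K$. Pull back $Y$ and $\varphi'$ by it.

Next we flatten, much as in [Gu]. Let $\rho=|z|^2+\mu(x)$, where $\mu\ge0$ is smooth, proper and vanishes exactly on $h(A)$. Let $b\colon(0,\infty)\to(0,1]$ be smooth and non-decreasing, with $b(0^+)=0$. The map $(x,z)\mapsto(x,b(\rho)z)$ is a homeomorphism of $E$ that fixes $K$ and is a diffeomorphism off $K$. The new vertical velocity is
$$b(\rho)Y_z+b'(\rho)(Y\rho)\,z .$$
The quantities $Y_z$ and $(Y\rho)z$ are bounded on each compact shell $\{\rho_0\le\rho\le1\}$. So we can take $b$ and $b'$ small enough near 0 to make this velocity tend to zero at $K$.

The transported field extends continuously to $K$ and satisfies (1). Multiply it by a positive smooth function, equal to 1 near $K$, to make it bounded. This is $\mathcal F$.

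The transported function $\varphi'$ is proper on $E\setminus K$, tends to $-\infty$ at $K$, and has negative derivative along $\mathcal F$. This gives (3), and shows that no solution leaves $K$. By (4.6) that derivative is bounded below near $K$, so no solution reaches $K$ in finite time. ∎

## 5. Dissipative equations

### 5.1. The reduced equation

**Theorem 5.1.** *Let $S$ be a squeezing semiflow that is injective on its global attractor $A$. Suppose that the orbits in $A$ solve $\dot u=\mathcal G(u)$ for a continuous map $\mathcal G\colon A\to H$. Let $L\colon H\to\mathbb R^k$ be bounded and linear. Assume that, for all $u,v\in A$,*
$$|u-v|\le c\,|Lu-Lv|^\alpha,\qquad|\mathcal G(u)-\mathcal G(v)|\le c\,|u-v|^\beta,$$
*where $\alpha,\beta\in(0,1)$ and $\alpha(1+\beta)>1$. Then, for some $N$, there is a continuous vector field $\mathcal F$ on $\mathbb R^k\times\mathbb R^N$, smooth off $K=LA\times\{0\}$, such that:*

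1. *solutions of $\dot x=\mathcal F(x)$ are unique and defined for all real times;*
2. *$\mathcal F(Lu,0)=(L\mathcal G(u),0)$ for $u\in A$;*
3. *$K$ is the global attractor of $\mathcal F$.*

*Proof.* Apply Theorem 3.3, and then Theorem 4.1 with $h=L|A$ and $V=L\mathcal G$. It only remains to prove uniqueness inside $K$.

Let $(Lu(t),0)$ be a solution, with $u(t)\in A$. For fixed $t$ put
$$e(\tau)=\sup_{0\le s\le\tau}|u(t+s)-S(s)u(t)| .$$
The curves $Lu(t+s)$ and $LS(s)u(t)$ solve the same equation and start at the same point. So they differ by at most $\mathrm{const}\cdot\tau e(\tau)^\beta$. Hence $e(\tau)\le\mathrm{const}\cdot(\tau e(\tau)^\beta)^\alpha$, that is,
$$e(\tau)\le\mathrm{const}\cdot\tau^{\alpha/(1-\alpha\beta)}=o(\tau),$$
uniformly in $t$. Divide $[t_0,t]$ into $n$ equal steps and use that $S(s)$ is $e^{\Lambda s}$-Lipschitz. We get $|u(t)-S(t-t_0)u(t_0)|\le n\,o(1/n)\to0$. So $u$ is an orbit of $S$. Since $S$ is injective on $A$, solutions are unique in both time directions. ∎

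### 5.2. The Navier–Stokes equations

**Corollary 5.2.** *Consider the Navier–Stokes equations on the two-dimensional torus with zero mean, or on a smooth bounded planar domain with no-slip boundary conditions. Let the viscosity be positive and the force be time-independent and in $L^2$. Then there are a bounded linear map $L$, injective on the global attractor $A$, and an ordinary differential equation with unique solutions that has $LA$ as its global attractor and reproduces the dynamics on $A$.*

*Proof.* We use the standard notation and estimates of [CF, T]. Let $\mathcal A$ be the Stokes operator, with eigenvalues $\lambda_n\ge c\,n$, and let $\|u\|=|\mathcal A^{1/2}u|$. Consider
$$\dot u+\nu\mathcal Au+\chi(\|u\|)B(u,u)=f,$$
with $\chi$ smooth and $0\le\chi\le1$. The usual estimates for $|u|$ and $\|u\|$ hold with constants independent of $\chi$. They give a number $\rho$ such that every bounded complete solution has $\|u\|\le\rho$.

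Take $\chi=1$ on $[0,\rho]$ and $\chi=0$ on $[\rho+1,\infty)$. The bounded complete solutions are then those of the Navier–Stokes equations. A large ball $C=\{\|u\|\le R\}$ is forward invariant, because the equation is linear near its boundary. It is convex and compact in $H$, and its global attractor is $A$.

Let $u,y$ be orbits in $C$ and $v=u-y$. The nonlinear terms contribute
$$\chi(\|u\|)(B(v,y),v)+\big(\chi(\|u\|)-\chi(\|y\|)\big)(B(y,y),v)$$
to the energy identity for $v$. By Ladyzhenskaya's inequality this is at most $c_R(|v|\|v\|+|v|^{1/2}\|v\|^{3/2})$ in absolute value. Hence
$$\tfrac d{dt}|v|^2\le-\nu\|v\|^2+c_R'|v|^2 .$$
If $P$ projects on the first $n$ eigenfunctions, then $\|v\|^2\ge\lambda_{n+1}(|v|^2-|Pv|^2)$. So the semiflow is squeezing, taking $n$ large. The same computation is valid in any construction of solutions by Galerkin approximation, and gives their uniqueness.

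The solutions in $A$ are analytic and uniformly bounded in a fixed complex strip about the real time axis [CF]. So $S(t)$ is injective on $A$, and all time derivatives are uniformly bounded in $H$. For two such solutions, $|v(t)|\le e^\Lambda|v(0)|$ on $[0,1]$. Interpolating between this bound and the bound for the fourth derivative gives $|\dot v(0)|\le\mathrm{const}\cdot|v(0)|^{3/4}$. Thus we can take $\beta=3/4$.

The attractor has finite box dimension $d$ and is bounded in the domain of $\mathcal A$. So it lies within $O(1/n)$ of the span of $n$ eigenfunctions, and its thickness exponent $\tau$ is at most 1. By Hunt and Kaloshin [HK], if
$$0<\alpha<\frac{k-2d}{k(1+\tau/2)},$$
then almost every bounded linear map $H\to\mathbb R^k$ has an $\alpha$-Hölder inverse on the image of $A$. For large $k$ we can take $\alpha=3/5$. Then $\alpha(1+\beta)=21/20$, and Theorem 5.1 applies. The required linear map is $u\mapsto(Lu,0)$. ∎

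**Remark 5.3.** The same estimates show that $\dot u+\mathcal Au=F(u)$ is squeezing on a large ball of the domain of $\mathcal A^{1/2}$. Here $\mathcal A$ is any positive self-adjoint operator with compact inverse, and $F\colon H\to H$ is bounded and Lipschitz. In this class there are attractors containing two distinct orbits that approach each other faster than any exponential [EKZ]. For them, no field satisfying (2) of Theorem 5.1 with $L$ linear and injective on $A$ can be Lipschitz on $K$.

**Remark 5.4.** The reduced equation reproduces the orbits in $A$ and the fact that $A$ attracts. It is not an inertial form, since its transient orbits are not claimed to follow those of the original equation. We do not know whether the squeezing hypothesis can be replaced by the hypotheses of [PRS].
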